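\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage{amssymb,amsthm,amsmath,enumerate,hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\aaa}{\mathfrak{a}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\eps}{\varepsilon}

\newtheorem{teo}{Theorem}[section]
\newtheorem{cor}[teo]{Corollary}
\newtheorem{lema}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{fact}[teo]{Fact}
\newtheorem{setting}[teo]{Setting}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[teo]{Remark}
\newtheorem{ex}[teo]{Example}
\numberwithin{equation}{section}

\title[A finite-volume Auslander theorem]{A finite-volume Auslander theorem from the Abels--Margulis--Soifer lemma}
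\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Auslander conjecture predicts that a group of affine transformations acting properly discontinuously and cocompactly on $\RR^n$ is virtually polycyclic.
We consider volume-preserving actions for which the quotient is only assumed to have finite volume.
We prove that such a group is virtually polycyclic if and only if the unipotent radical of its Zariski closure acts freely, and that the quotient is then compact.
This applies whenever the linear part is completely reducible, and to all complete flat Lorentzian manifolds of finite volume.
The proof rests on a polynomial bound for a weighted count of the elements that bring a large ball back to itself.
We obtain it by using the Abels--Margulis--Soifer lemma to turn these elements into a code that can be deciphered.
\end{abstract}

\maketitle

\section{Introduction}

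\subsection{The Auslander conjecture}

Let $\Gamma$ be a group of affine transformations of $\RR^n$ acting properly discontinuously.
The Auslander conjecture \cite{A} states that if $\Gamma\backslash\RR^n$ is compact, then $\Gamma$ is virtually polycyclic.
It has been proved for $n\leq 3$ by Fried--Goldman \cite{FG}, for $n\leq 5$ by Tomanov \cite{T}, and for $n\leq 6$ by Abels--Margulis--Soifer \cite{AMS4}.
It is also known when the linear part preserves a quadratic form of signature $(n-1,1)$ or $(n-2,2)$ \cite{GK,AMS3}, and when the simple factors of the Zariski closure have real rank at most one \cite{GM,T}.
Some hypothesis on the size of the quotient is needed.
Answering a question of Milnor \cite{Mi}, Margulis \cite{Ma1} found proper affine actions of nonabelian free groups on $\RR^3$, and there are now many examples with semisimple linear part \cite{AMS2,S,DGK}.

When $\Gamma$ preserves Lebesgue measure, there is a natural hypothesis weaker than compactness: that $\Gamma$ have \emph{finite covolume}, meaning that a measurable fundamental domain has finite volume.
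For Euclidean isometries the two hypotheses are equivalent, by Bieberbach's theorems, while for symmetric spaces of noncompact type they are not.
The proofs cited above use compactness to compute the cohomological dimension of $\Gamma$, or to move every point into a fixed bounded set.
Neither is possible under the weaker hypothesis, and $\Gamma$ is not even known beforehand to be finitely generated.

\subsection{Affine groups of finite covolume}

Our main result is the following.

\begin{teo} \label{thm:main}
Let $\Gamma$ be a group of volume-preserving affine transformations of $\RR^n$ acting properly discontinuously with finite covolume.
Let $U$ be the unipotent radical of the Zariski closure of $\Gamma$.
The following are equivalent:
\begin{enumerate}
\item $U$ acts freely on $\RR^n$;
\item $\Gamma$ is virtually solvable;
\item $\Gamma$ is virtually polycyclic, $\Gam ma\backslash\RR^n$ is compact, and $U$ acts simply transitively on $\RR^n$.
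\end{enumerate}
\end{teo}

The substantial implication is $(1)\Rightarrow(3)$.
In the cocompact case, $(2)\Rightarrow(3)$ is classical, see \cite{FG}.

\begin{cor} \label{cor:manifolds}
Let $M$ be a connected complete affine manifold with a parallel volume form, of finite total volume.
Suppose that the linear holonomy of $M$ is completely reducible, or that it preserves a Lorentzian form.
Then $M$ is compact and $\pi_1(M)$ is virtually polycyclic.
\end{cor}

The Lorentzian case extends the theorem of Goldman--Kamishima \cite{GK} from compact manifolds to manifolds of finite volume.

We deduce Theorem~\ref{thm:main} from a statement about nilpotent groups.
By a real algebraic group we mean the group of real points of a linear algebraic group defined over $\RR$.
Let $G=L\ltimes U$ be such a group, with $L$ reductive and $U$ unipotent, and let $\ell:G\to L$ be the projection.
Write $l(u)=lul^{-1}$.
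The group $G$ acts on $U\simeq G/L$ by $(ul)\cdot x=u\,l(x)$, so that
\begin{equation} \label{eqn:action}
g\cdot(xu)=(g\cdot x)\,\ell(g)(u)\quad\text{for all } g\in G,\ x,u\in U.
\end{equation}

\begin{teo} \label{thm:nil}
Let $\Gamma$ be a Zariski-dense subgroup of $G=L\ltimes U$ acting properly discontinuously on $U$, preserving Haar measure, with finite covolume.
Then $\Gamma$ is virtually polycyclic and $\Gamma\backslash U$ is compact.
\end{teo}

For compact quotients, actions of this kind are the subject of the generalizations of the Auslander conjecture studied in \cite{T,BDD,DP}.

\begin{remark}
We do not prove the Auslander conjecture in full.
For volume-preserving groups, Theorem~\ref{thm:main} reduces both the conjecture and its finite-volume strengthening to the assertion that $U$ acts freely.
We do not know how to prove this assertion in general.
Freeness enters our argument as follows: an element sending $x$ to $y$ is determined by $x$, $y$ and its image in $L$.
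Otherwise there is a further unipotent factor, which we cannot control.
\end{remark}

\subsection{A counting theorem} \label{subsec:counting}

Theorem~\ref{thm:nil} follows from an estimate that involves no assumption on the quotient.

\begin{setting} \label{setting}
Let $G=L\ltimes U$ be as above, with $L$ Zariski-connected, noncompact, and acting faithfully on $U$.
Let $\Gamma$ be a subgroup of $G$ acting properly discontinuously on $U$.
We assume that $\ell|_\Gamma$ is injective and that $\ell(\Gamma)$ is discrete and Zariski-dense in $L$.
\end{setting}

Fix a Cartan decomposition $L=K\exp(\aaa^+)K$, with Cartan projection $\mu:L\to\aaa^+$.
For $g\in G$ we write $\mu(g)=\mu(\ell(g))$.
Let $\uu=\uu_1\oplus\dots\oplus\uu_\delta$ be an $L$-invariant splitting of the lower central series of the Lie algebra of $U$.
Give each $\uu_d$ a Euclidean structure for which $K$ is orthogonal and $\aaa$ is symmetric.
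Choose an orthonormal basis $e_1,\dots,e_n$ of $\uu$ such that $e_i$ lies in some $\uu_{d_i}$ and has weight $\lambda_i\in\aaa^*$.
For $v_d\in\uu_d$ and $R>0$, set
$$\Big|\exp\sum_d v_d\Big|:=\max_d\|v_d\|^{1/d},\qquad B_R:=\{u\in U \,:\, |u|\leq R\}.$$
The Haar measure of $B_R$ is proportional to $R^D$, where $D:=\sum_i d_i$.
Finally, set
$$\rho(X):=\sum_{i=1}^n\max(0,-\lambda_i(X)),\qquad D_*:=\max_{X\in\aaa\smallsetminus\{0\}}\ \sum_{\lambda_i(X)=0}d_i.$$
Thus $e^{-\rho(\mu(g))}$ is the product of those singular values of $\ell(g)$ on $\uu$ that are less than $1$.
By faithfulness the $\lambda_i$ span $\aaa^*$, so $D_*<D$.
If $U=\RR^n$, then $B_R$ is a Euclidean ball and $D=n$.

\begin{teo} \label{thm:count}
In the setting~\ref{setting}, for any $\eps>0$ there exists $C>0$ such that for all $R\geq 1$,
$$\sum_{\gamma\in\Gamma,\ \gamma\cdot B_R\cap B_R\neq\emptyset}e^{-\rho(\mu(\gamma))}\leq C\,R^{D_*+\eps}.$$
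\end{teo}

Proper discontinuity only says that this sum is finite.
It gives no bound in terms of $R$ for the number of terms, nor for the size of $\mu(\gamma)$, and we do not prove any.

\begin{cor} \label{cor:volume}
In the setting~\ref{setting}, suppose that $\Gamma$ preserves Haar measure.
Then $D-D_*\geq 2$, and for any $\eps>0$ there exists $c>0$ such that for all $R\geq1$, the image of $B_R$ in $\Gamma\backslash U$ has volume at least $c\,R^{D-D_*-\eps}$.
In particular, $\Gamma$ has infinite covolume.
\end{cor}

\begin{ex}
Suppose that $\Gamma$ acts properly discontinuously on $\RR^n$, and that its linear part is Zariski-dense in a noncompact Zariski-connected semisimple group acting irreducibly.
Then we are in the setting~\ref{setting} (see Section~\ref{subsec:proof-nil}).
For $\mathrm{SO}(p,q)$ acting on $\RR^{p+q}$ we have $D_*=p+q-2$.
So the image of the ball of radius $R$ has volume at least $cR^{2-\eps}$, whether or not $\Gamma$ is finitely generated.
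\end{ex}

Discreteness of $\ell(\Gamma)$ and injectivity of $\ell|_\Gamma$ cannot simply be dropped.
For a Sol lattice $\ZZ^2\rtimes\ZZ$ acting on $\RR^3$ we have $D_*=1$, while the sum in Theorem~\ref{thm:count} is at least $cR^3$ (see Section~\ref{subsec:proof-volume}).

The proof of Theorem~\ref{thm:count} starts from the idea behind the Abels--Margulis--Soifer lemma \cite{AMS1}: any element can be put in general position by multiplying it by an element of a fixed finite set.
Benoist \cite{Be} and Kassel--Potrie \cite{KP} use this idea to compare Cartan and Jordan projections.
Quint \cite{Q} uses it to prove that the growth indicator of a discrete group is concave, and Section~\ref{sec:linear} is a variant of his argument.
We use it to concatenate the elements counted in Theorem~\ref{thm:count}.
Between them we insert words of length about $\log R$ whose growth is nearly critical.
These words shrink the hyperbolic directions of $B_R$ to bounded size.
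Proper discontinuity then allows us to recover the factors from their product, up to about $R^{D_*}$ choices per factor.
Taking long products gives the bound, as in Karush's proof of the Kraft--McMillan inequality \cite{Kar}.

The affine subspaces that we follow along these products go back to \cite{Ma1,AMS2,S}.
The weight $e^{-\rho}$ is a singular value function in the sense of Falconer \cite{F}.
Volumes of intersections of translates were used by Margulis \cite{Ma2} to obstruct compact quotients of other homogeneous spaces.

\subsection{Organization of the paper}

Section~\ref{sec:linear} sets up corrected products and the growth indicator in $L$.
Section~\ref{sec:nil} describes how corrected products act on $U$, and bounds the growth indicator.
In Section~\ref{sec:count} we prove a counting estimate, assuming that a nearly critical alphabet is given.
In Section~\ref{sec:alphabet} we construct such alphabets and prove Theorem~\ref{thm:count}.
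The results on finite covolume are deduced in Section~\ref{sec:covolume}.

\section{The linear setting} \label{sec:linear}

In Sections \ref{sec:linear} to~\ref{sec:alphabet} we work in the setting~\ref{setting}.
We endow $\aaa$ with a Euclidean norm invariant under the Weyl group.
Then (see e.g.\ \cite[Lem.\,2.3]{Ka})
\begin{equation} \label{eqn:mu}
\|\mu(g_1gg_2)-\mu(g)\|\leq\|\mu(g_1)\|+\|\mu(g_2)\|.
\end{equation}
We call a constant \emph{absolute} if it depends only on $G$, on $\Gamma$, and on the choices made in Sections \ref{subsec:counting} and~\ref{subsec:correct}.
The symbol $C_0$ stands for an absolute constant $\geq1$, which may increase from line to line.

\subsection{Corrected products} \label{subsec:correct}

Let $P=Z_L(\aaa)N$ be the minimal parabolic subgroup associated with $\aaa^+$, let $N^-$ be the opposite unipotent group, and let $\cF=L/P$.
The group $G$ acts on $\cF$ through $\ell$.
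For each $\xi\in\cF$ choose $k_\xi\in K$ with $\xi=k_\xi P$, and set
$$\pi(g,\xi):=k_{g\xi}^{-1}\,\ell(g)\,k_\xi\in P.$$
This is a cocycle: $\pi(gg',\xi)=\pi(g,g'\xi)\,\pi(g',\xi)$.

The following is the form of the Abels--Margulis--Soifer argument that we need.
Its conclusion does not involve proximality, and holds even when $\mu(\gamma)$ is on a wall of $\aaa^+$.

\begin{lema} \label{lem:AMS}
There exist a finite set $F\subset\Gamma$ and a compact set $\Omega\subset P$, with $a^{-1}\Omega a\subset\Omega$ for all $a\in\exp(\aaa^+)$, such that for any $\gamma\in\Gamma$ and $\xi\in\cF$ we can find $f\in F$ with
$$\pi(\gamma f,\xi)\in\exp(\mu(\gamma))\,\Omega.$$
\end{lema}

\begin{proof}
Given $(k,\xi)\in K\times\cF$, the set of $l\in L$ with $kl\xi\in N^-P/P$ is nonempty and Zariski-open, so it meets $\ell(\Gamma)$.
Since $K\times\cF$ is compact, there are a finite set $F\subset\Gamma$ and a compact set $\Omega^-\subset N^-$ such that for every $(k,\xi)$, some $f\in F$ satisfies $k\ell(f)\xi\in\Omega^-P/P$.

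Write $\ell(\gamma)=k'ak$ with $a=\exp\mu(\gamma)$, and choose such an $f$.
Then $k\ell(f)k_\xi=wp$ with $w\in\Omega^-$ and $p\in P$ bounded, so
$$\ell(\gamma f)k_\xi=k'(awa^{-1})\,ap.$$
Conjugation by $a$ does not expand $N^-$.
Hence $k'(awa^{-1})=k_{\gamma f\xi}\,p'$ with $p'\in P$ bounded, and $\pi(\gamma f,\xi)=a\,(a^{-1}p'a)\,p$.
Finally, the conjugates of a compact subset of $P$ by all $a^{-1}$, for $a\in\exp(\aaa^+)$, remain in a compact set.
This gives $\Omega$.
\end{proof}

For each $(\gamma,\xi)$ we fix such an $f$ and write $\gamma_\xi:=\gamma f$.

\begin{defi}
Let $\gamma_1,\dots,\gamma_k\in\Gamma$ and $\xi_0\in\cF$.
Define inductively $g_j:=(\gamma_j)_{\xi_{j-1}}$ and $\xi_j:=g_j\xi_{j-1}$.
The element $\sigma=g_k\cdots g_1$ is the \emph{corrected product} of the \emph{letters} $\gamma_1,\dots,\gamma_k$, \emph{starting} at $\xi_0$ and \emph{ending} at $\xi_k$.
\end{defi}

By the cocycle relation and the invariance of $\Omega$, we have $\pi(\sigma,\xi_0)\in\exp(\sum_j\mu(\gamma_j))\,\Omega^k$.
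So \eqref{eqn:mu} gives
\begin{equation} \label{eqn:additive}
\Big\|\mu(\sigma)-\sum_{j=1}^k\mu(\gamma_j)\Big\|\leq C_0k.
\end{equation}

\subsection{A consequence of discreteness}

Since $\ell$ embeds $\Gamma$ discretely in $L$, a comparison of volumes gives
\begin{equation} \label{eqn:crude}
\#\{\gamma\in\Gamma \,:\, \|\mu(\gamma)\|\leq t\}\leq e^{C_0(1+t)}.
\end{equation}
For $X\in\aaa$, consider the finite \emph{alphabet}
$$\Gamma(X):=\{\gamma\in\Gamma \,:\, \|\mu(\gamma)-X\|\leq1\}.$$

\begin{lema} \label{lem:decode}
Fix $X_1,\dots,X_k\in\aaa$ and $\xi\in\cF$.
There are at most $C_0^k$ choices of letters $\gamma_j\in\Gamma(X_j)$ and of a starting point for which the corrected product ends at $\xi$.
\end{lema}

\begin{proof}
By induction it is enough to treat $k=1$.
Suppose that $g=\gamma_\eta$ and $g'=\gamma'_{\eta'}$ satisfy $g\eta=g'\eta'=\xi$, with $\gamma,\gamma'\in\Gamma(X_1)$.
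Then
$$\ell(g^{-1}g')\in K\,\Omega^{-1}\exp\big(\mu(\gamma')-\mu(\gamma)\big)\,\Omega\,K,$$
which is bounded.
By \eqref{eqn:crude} there are boundedly many possibilities for $g$.
Each of them determines $\eta$, and determines $\gamma$ up to $\#F$ choices.
\end{proof}

In particular, for a fixed starting point, each element of $\Gamma$ is the corrected product of at most $C_0^k$ such sequences of letters.

\subsection{The growth indicator}

Following Quint \cite{Q}, define $\psi:\aaa\to\RR\cup\{-\infty\}$ by
$$\psi(X):=\limsup_{t\to+\infty,\ Y\to X}\ \frac1t\log\#\Gamma(tY).$$
This function is upper semicontinuous and positively homogeneous, and $\psi(0)=0$ by \eqref{eqn:crude}.

\begin{lema} \label{lem:psi}
\begin{enumerate}
\item The function $\psi$ is concave.
\item If $\varphi\in\aaa^*$ satisfies $\psi\leq\varphi$, then $\sum_{\|\mu(\gamma)\|\leq T}e^{-\varphi(\mu(\gamma))}\leq e^{o(T)}$ as $T\to+\infty$.
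\item Let $\Phi\subset\aaa^*$ be compact and convex.
If $\psi\leq\max_{\varphi\in\Phi}\varphi$, then $\psi\leq\varphi$ for some $\varphi\in\Phi$.
\end{enumerate}
\end{lema}

\begin{proof}
(1) Suppose that $\psi(X)$ and $\psi(X')$ are finite, and let $\eta>0$.
Choose $t\geq1/\eta$ and $Y$ within $\eta$ of $X$ with $\#\Gamma(tY)\geq e^{t(\psi(X)-\eta)}$.
Choose $t',Y'$ similarly for $X'$.
Form the corrected products of $\lfloor T/t\rfloor$ letters of $\Gamma(tY)$ and $\lfloor T/t'\rfloor$ letters of $\Gamma(t'Y')$, from a fixed starting point.
By Lemma~\ref{lem:decode}, for large $T$ we get at least $e^{T(\psi(X)+\psi(X')-C_0\eta)}$ distinct elements.
By \eqref{eqn:additive}, their Cartan projections lie within $C_0\eta T$ of $T(X+X')$.
Cover this region by polynomially many unit balls and let $T\to+\infty$.
We find $Z$ within $C_0\eta$ of $X+X'$ with $\psi(Z)\geq\psi(X)+\psi(X')-C_0\eta$.
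By semicontinuity, $\psi(X+X')\geq\psi(X)+\psi(X')$.

(2) Suppose that the sum exceeds $e^{2\eta T}$ for some $\eta>0$ and arbitrarily large $T$.
Covering again by unit balls, we find $X_T$ with $\|X_T\|\leq T+1$ and $\log\#\Gamma(X_T)\geq\varphi(X_T)+\eta T$.
Any limit point $Y$ of $X_T/T$ satisfies $\psi(Y)\geq\varphi(Y)+\eta$, which is a contradiction.

(3) The convex cone $\{(X,h): h\leq\psi(X)\}$ is disjoint from the open convex cone $\{(X,h): h>\max_\Phi\varphi(X)\}$.
The second cone projects onto $\aaa$.
So a separating hyperplane is the graph of a linear form lying between $\psi$ and $\max_\Phi\varphi$.
A linear form bounded above by the support function of $\Phi$ belongs to $\Phi$.
\end{proof}

\section{The nilpotent setting} \label{sec:nil}

We now study the action of corrected products on $U$.
A reader interested only in completely reducible linear parts may take $U=\RR^n$ throughout.

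\subsection{Preliminaries: boxes in $U$}

The function $|\cdot|$ is $K$-invariant.
The Baker--Campbell--Hausdorff formula gives
\begin{equation} \label{eqn:triangle}
|u^{-1}|=|u|\qquad\text{and}\qquad|uu'|\leq C_0(1+|u|+|u'|).
\end{equation}
If $I\subset\{1,\dots,n\}$ and the $e_i$, $i\in I$, span a subalgebra, we denote the corresponding subgroup by $U_I$.
Its Haar measure is Lebesgue measure in exponential coordinates.
For $u\in U_I$ and $X\in\aaa$ we have
\begin{equation} \label{eqn:dilate}
|\exp(X)(u)|\leq\max_{i\in I}e^{\lambda_i(X)/d_i}\,|u|.
\end{equation}
Elements of $\Omega^{\pm1}$ change $|\cdot|$ by a factor of at most $C_0$.

Suppose that $I=I_1\sqcup I_2$ and that all three sets span subalgebras.
Then multiplication $U_{I_1}\times U_{I_2}\to U_I$ is a measure-preserving bijection, and
\begin{equation} \label{eqn:factor}
|u_1|,\,|u_2|\leq C_0(1+|u_1u_2|)\quad\text{for all }(u_1,u_2)\in U_{I_1}\times U_{I_2}.
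\end{equation}
Indeed, in exponential coordinates, multiplication adds to each coordinate of degree $d$ a polynomial of weighted degree $\leq d$ in the coordinates of lower degree.
Its inverse therefore has the same form.

\subsection{Split alphabets and planes}

Let $C_1$ be an absolute constant, chosen large compared with the constants $C_0$ appearing below (which do not depend on it).

\begin{defi} \label{def:split}
Let $\theta\geq C_1$ and $m\geq C_1\theta$.
A vector $X\in\aaa$ with $\Gamma(X)\neq\emptyset$ is \emph{$(m,\theta)$-split} if $\{1,\dots,n\}$ is the union of the three sets
$$I^-=\{i:\lambda_i(X)\leq-m\},\quad I^0=\{i:|\lambda_i(X)|\leq\theta\},\quad I^+=\{i:\lambda_i(X)\geq m\}.$$
\end{defi}

Fix such an $X$, and set $q:=e^{-m/(2\delta)}$.
We have $q\,e^{C_0\theta}\leq e^{-m/(4\delta)}\leq1/2$.
From now on, $C$ and $c$ denote positive constants that may depend on $X$, but not on the length of any product, nor on the parameters $R$ and $\tau$ introduced later.

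Weights add under brackets and $2\theta<m$.
So $I^-$, $I^0$, $I^+$ and $I^0\cup I^+$ span subalgebras.
We denote the corresponding groups by $U^-$, $U^0$, $U^+$ and $U^{\geq}=U^0\ltimes U^+$.
We set $D^0:=\sum_{i\in I^0}d_i$ and $D^+:=\sum_{i\in I^+}d_i$.
Since $X$ is within distance $1$ of $\aaa^+$, every positive root is $\geq-C_0$ on $X$.
It follows that $P$ normalizes $U^+$ and $U^{\geq}$.
We identify $U^{\geq}/U^+$ with $U^0$, and call the image in $U^0$ of an element of $U^{\geq}$ its \emph{class}.
Taking classes does not increase $|\cdot|$.

A \emph{plane} $A$ consists of a point $\xi\in\cF$, its \emph{direction}, and a subset of $U$ of the form $z\,k_\xi(U^{\geq})$.
We also write $A$ for this subset.
By \eqref{eqn:action}, the group $G$ acts on planes.
Corrected products applied to a plane always start at its direction.

Let $z_A$ be a point of $A$ minimizing $|\cdot|$, and set $\dist(A):=|z_A|$.
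The chart
$$\kappa_A:U^{\geq}\longrightarrow A,\qquad\kappa_A(w):=z_A\,k_\xi(w),$$
transports Haar measure to a measure $\vol_A$ on $A$.
Any other base point of $A$ gives the same measure.
By \eqref{eqn:triangle},
\begin{equation} \label{eqn:plane-volume}
\vol_A(A\cap B_R)\leq C_0R^{D^0+D^+}\quad\text{for all } R\geq1.
\end{equation}

\subsection{A uniform contraction property}

\begin{lema} \label{lem:contract}
There exists $r\geq1$, depending on $X$, such that for any plane $A$ and any corrected product $\sigma$ of $k$ letters of $\Gamma(X)$,
$$\dist(\sigma A)\leq r+q^k\,\dist(A).$$
\end{lema}

\begin{proof}
Let $\xi$ be the direction of $A$ and let $g=\gamma_\xi$, with $\gamma\in\Gamma(X)$.
Write $\pi(g,\xi)=ap$ with $a=\exp\mu(\gamma)$ and $p\in\Omega$.
Decompose $p(k_\xi^{-1}(z_A))=u^-w$ with $u^-\in U^-$ and $w\in U^{\geq}$.
By \eqref{eqn:action}, the plane $gA$ contains $(g\cdot1)\,k_{g\xi}(a(u^-))$.
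By \eqref{eqn:triangle}--\eqref{eqn:factor},
$$\dist(gA)\leq C+C_0\,e^{-(m-C_0)/\delta}\,\dist(A)\leq C+q\,\dist(A).$$
Iterating, we may take $r=2C$.
\end{proof}

Let $\cK$ be the set of planes $A$ with $\dist(A)\leq2r$.
It is stable under corrected products of letters of $\Gamma(X)$.
Let $\sigma=g_k\cdots g_1$ be such a product, let $A_0\in\cK$, and set $A_j=g_jA_{j-1}$.
In the charts, $g_j$ acts on $U^{\geq}$ by
\begin{equation} \label{eqn:T}
T_j(w):=\kappa_{A_j}^{-1}\big(g_j\cdot\kappa_{A_{j-1}}(w)\big)=u_j\,\pi_j(w),
\end{equation}
where $u_j\in U^{\geq}$ satisfies $|u_j|\leq C$, and $\pi_j\in\exp(\mu(\gamma_j))\Omega$.

The next lemma says that $\sigma$ stretches a bounded set over a large part of $\sigma A_0$.
It is important that this bounded set does not depend on $k$.

\begin{lema} \label{lem:shadow}
There exists $r'>0$, depending on $X$, with the following property.
For any $A_0\in\cK$ and any corrected product $\sigma$ of $k$ letters of $\Gamma(X)$, there is a compact set $E\subset U^0$, of measure at least $c\,e^{-C_0\theta k}$ and contained in the box of radius $Ce^{C_0\theta k}$, such that
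$$\kappa_{\sigma A_0}(ov)\in\sigma\cdot B_{r'}\quad\text{for all } o\in E \text{ and all } v\in U^+ \text{ with } |v|\leq q^{-k}.$$
\end{lema}

\begin{proof}
The map $T_j$ induces an affine automorphism $\overline T_j$ of $U^0=U^{\geq}/U^+$.
It has Jacobian at least $e^{-C_0\theta}$, and satisfies $|\overline T_j(o)|\leq C+e^{C_0\theta}|o|$.
For $o_0\in U^0\cap B_1$, set $o_j:=\overline T_j(o_{j-1})$, so that $|o_j|\leq Ce^{C_0\theta j}$.
Let $E$ be the set of all points $o_k$ obtained in this way.
It has the stated size and measure.

We have $T_j(o_{j-1})=o_jb_j$ with $b_j\in U^+$ and $|b_j|\leq Ce^{C_0\theta j}$, by \eqref{eqn:factor}.
Given $v_k\in U^+$ with $|v_k|\leq q^{-k}$, define backwards
$$v_{j-1}:=\pi_j^{-1}(b_j^{-1}v_j)\in U^+.$$
Then $T_j(o_{j-1}v_{j-1})=o_jv_j$.
Since $\pi_j^{-1}$ contracts $|\cdot|$ on $U^+$ by the factor $C_0e^{-(m-C_0)/\delta}$, we have
$$|v_{j-1}|\leq q\,\big(|v_j|+Ce^{C_0\theta j}\big).$$
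Therefore $|v_0|\leq1+C\sum_{j\geq1}(qe^{C_0\theta})^j\leq C$.
So $\kappa_{A_0}(o_0v_0)$ lies in a box $B_{r'}$ depending only on $X$, and $\sigma$ maps it to $\kappa_{\sigma A_0}(o_kv_k)$.
\end{proof}

\subsection{A consequence of proper discontinuity}

We shall use proper discontinuity in the following form.
For any fixed $s>0$, the sets $\gamma\cdot B_s$, for $\gamma\in\Gamma$, have \emph{bounded overlap}: a point of $U$ lies in at most $\#\{\gamma:\gamma\cdot B_s\cap B_s\neq\emptyset\}$ of them.

\begin{prop} \label{prop:growth}
We have $\psi\leq\rho$.
\end{prop}

\begin{proof}
Set $\rho^+(X):=\sum_i\max(0,\lambda_i(X))$.
Let $X$ be $(m,\theta)$-split.
Fix $A_0\in\cK$, and let $\sigma$ be a corrected product of $k$ letters of $\Gamma(X)$.
The maps \eqref{eqn:T} satisfy $|T_j^{-1}(w)|\leq e^{C_0\theta}(C+|w|)$, and $T_j^{-1}$ has Jacobian at least $e^{-\rho^+(X)-C_0}$.
The set $\kappa_{\sigma A_0}(U^{\geq}\cap B_1)$ lies in a box $B_s$ depending only on $X$.
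Applying $\sigma^{-1}$ to it, we see that $\sigma^{-1}\cdot B_s$ contains a subset of $A_0$ which has measure at least $c\,e^{-k(\rho^+(X)+C_0)}$ and lies in the box of radius $Ce^{C_0\theta k}$.

By bounded overlap and \eqref{eqn:plane-volume}, there are at most $Ce^{k(\rho^+(X)+C_0\theta)}$ distinct elements $\sigma$.
By Lemma~\ref{lem:decode}, there are at least $(\#\Gamma(X)/C_0)^k$.
Letting $k\to+\infty$ gives
$$\log\#\Gamma(X)\leq\rho^+(X)+C_0\theta.$$

Now let $Y\neq0$.
If $t\to+\infty$ and $Y'\to Y$, with $\Gamma(tY')\neq\emptyset$, then $tY'$ is eventually $(m,\theta)$-split with $m$ proportional to $t$ and $\theta=o(t)$.
Hence $\psi\leq\rho^+$.
Finally, let $\iota=-w_0$ be the opposition involution, so that $\mu(\gamma^{-1})=\iota\mu(\gamma)$.
Then $\psi\circ\iota=\psi$.
Moreover $\rho^+\circ\iota=\rho$, since the weights are permuted by the Weyl group.
\end{proof}

\section{A counting estimate assuming the existence of a nearly critical alphabet} \label{sec:count}

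Let $X$ be $(m,\theta)$-split.
For $R\geq1$ and $\tau\geq0$, let $\Sigma(R,\tau)$ be the finite set of those $\gamma\in\Gamma$ such that $\gamma\cdot B_R\cap B_R\neq\emptyset$ and
\begin{equation} \label{eqn:tau}
\lambda_i(\mu(\gamma))\leq\tau\ \text{ for } i\in I^-\cup I^0,\qquad\lambda_i(\mu(\gamma))\geq-\tau\ \text{ for } i\in I^0\cup I^+.
\end{equation}

\begin{prop} \label{prop:Kraft}
Let $\varphi\in\aaa^*$ satisfy $\psi\leq\varphi$.
Let $X$ be $(m,\theta)$-split with $\theta\geq C_1\|\varphi\|$, and suppose that it is nearly critical, in the sense that
$$\log\#\Gamma(X)\geq\varphi(X)-\theta.$$
Then for all $R\geq1$ and $\tau\geq0$,
$$\sum_{\gamma\in\Sigma(R,\tau)}e^{-\varphi(\mu(\gamma))}\leq C\,R^{D^0+C_0\theta/m}\,e^{C_0\tau}.$$
Here $C$ may depend on $X$, while $C_0$ is independent of $X$ and of $\varphi$.
\end{prop}

\begin{proof}
Let $k\geq1$ be the least integer such that
\begin{equation} \label{eqn:k}
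q^{-k}\geq C\,R\,e^{\tau}\,e^{C_0\theta k},
\end{equation}
where $C$ and $C_0$ are large enough for Steps 1 and~2 below.
Then $k\leq C+4\delta(\tau+\log R)/m$, and so
\begin{equation} \label{eqn:theta-k}
e^{\theta k}\leq C\,(Re^\tau)^{4\delta\theta/m}.
\end{equation}

A \emph{block} is a sequence of $2k+1$ letters: first $k$ letters of $\Gamma(X)$, then one letter $\gamma\in\Sigma(R,\tau)$, then $k$ more letters of $\Gamma(X)$.
Given a block and a plane $A\in\cK$, we write the corrected product as $\sigma'g\sigma$.
Here $\sigma$ and $\sigma'$ come from the first and last $k$ letters, and $g=\gamma_\xi$, where $\xi$ is the direction of $\sigma A$.

\medskip

$\bullet$ \textbf{Step 1: blocks preserve $\cK$.}
Since $\gamma\cdot B_R$ meets $B_R$ and $F$ is finite, there exist $x,y\in U$ with $g\cdot x=y$ and $|x|,|y|\leq C_0R$.
Write $\pi(g,\xi)=ap$ with $a=\exp\mu(\gamma)$ and $p\in\Omega$, and decompose
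$$p\big(k_\xi^{-1}(x^{-1}z_{\sigma A})\big)=u^-u,\qquad u^-\in U^-,\ u\in U^{\geq}.$$
Since $\sigma A\in\cK$, we have $|u^-|,|u|\leq CR$.
By \eqref{eqn:action}, for all $w\in U^{\geq}$,
\begin{equation} \label{eqn:g}
g\cdot\kappa_{\sigma A}(w)=z'\,k_{g\xi}\big(a(u\,p(w))\big),\qquad\text{where } z':=y\,k_{g\xi}(a(u^-)).
\end{equation}
By \eqref{eqn:tau}, $|z'|\leq CRe^\tau$.
Thus the plane $A':=g\sigma A$ satisfies $\dist(A')\leq CRe^\tau$.
Lemma~\ref{lem:contract} and \eqref{eqn:k} now give $\sigma'A'\in\cK$.

\medskip

$\bullet$ \textbf{Step 2: the set $g\sigma\cdot B_{r'}$ fills a definite part of $A'$.}
We claim that for $R':=CR\,e^{C_0(\theta k+\tau)}$,
\begin{equation} \label{eqn:fill}
\vol_{A'}\big(A'\cap B_{R'}\cap g\sigma\cdot B_{r'}\big)\geq c\,R^{D^+}e^{-C_0(\theta k+\tau)}.
\end{equation}
Let $E\subset U^0$ be given by Lemma~\ref{lem:shadow} for $A$ and $\sigma$.
Let $E'\subset U^0$ be the set of classes of the elements $u\,p(o)$, for $o\in E$.
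It has measure at least $c\,e^{-C_0\theta k}$, and lies in the box of radius $CRe^{C_0\theta k}$.

Take $o'\in E'$ and $v'\in U^+\cap B_R$, and set $w:=p^{-1}(u^{-1}o'v')$.
The class $o$ of $w$ belongs to $E$, and $|w|\leq CRe^{C_0\theta k}$.
By \eqref{eqn:factor} and \eqref{eqn:k}, we have $w=ov$ with $v\in U^+$ and $|v|\leq q^{-k}$.
Hence $\kappa_{\sigma A}(w)\in\sigma\cdot B_{r'}$.
By \eqref{eqn:g},
$$z'\,k_{g\xi}\big(a(o')\,a(v')\big)\in A'\cap g\sigma\cdot B_{r'}.$$
By \eqref{eqn:tau}, the set $a(U^+\cap B_R)$ contains $U^+\cap B_{Re^{-\tau}}$.
For the same reason, $a(E')$ has measure at least $c\,e^{-C_0(\theta k+\tau)}$ and lies in the box of radius $CRe^{C_0\theta k+\tau}$.
The points $z'k_{g\xi}(o''v'')$, with $o''\in a(E')$ and $v''\in U^+\cap B_{Re^{-\tau}}$, therefore form a set as required in \eqref{eqn:fill}.

\medskip

$\bullet$ \textbf{Step 3: deciphering a block.}
We claim that for any plane $A''$, the number of pairs consisting of a block and a plane $A\in\cK$ with $\sigma'g\sigma A=A''$ is at most
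$$M:=C\,R^{D^0}e^{C_0(\theta k+\tau)}.$$

By Lemma~\ref{lem:decode}, there are at most $C_0^k$ possibilities for the last $k$ letters together with $\sigma'$.
Fix one of them.
This determines $A'=\sigma'^{-1}A''$.

Every possible value of $h:=g\sigma$ satisfies \eqref{eqn:fill}, with the same $A'$ and the same $R'$.
By bounded overlap of the sets $h\cdot B_{r'}$ and by \eqref{eqn:plane-volume}, there are at most $CR^{D^0}e^{C_0(\theta k+\tau)}$ possibilities for $h$.
Fix one of them.
This determines $A=h^{-1}A'$ and its direction $\xi_0$.

Suppose that $h=g_1\sigma_1=g_2\sigma_2$ in two ways, with middle letters $\gamma_1,\gamma_2$.
By \eqref{eqn:additive}, both $\mu(\gamma_1)$ and $\mu(\gamma_2)$ are within $C_0k$ of $\mu(h)-kX$.
The cocycle relation gives
$$\pi(\sigma_1,\xi_0)\,\pi(\sigma_2,\xi_0)^{-1}=\pi(g_1,\sigma_1\xi_0)^{-1}\,\pi(g_2,\sigma_2\xi_0)\in\Omega^{-1}\exp\big(\mu(\gamma_2)-\mu(\gamma_1)\big)\,\Omega.$$
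Hence $\|\mu(\sigma_1\sigma_2^{-1})\|\leq C_0k$.
By \eqref{eqn:crude}, there are at most $e^{C_0k}$ possibilities for $\sigma$.
Each of them comes from at most $C_0^k$ sequences of letters, by Lemma~\ref{lem:decode}.
It also determines $g=h\sigma^{-1}$, and so determines $\gamma$ up to $\#F$ choices.
Since $\theta\geq1$, the claim follows.

\medskip

$\bullet$ \textbf{Step 4: long products.}
Let $Z$ be the sum to be estimated.
Near-criticality gives
$$Z_X:=\sum_{\gamma\in\Gamma(X)}e^{-\varphi(\mu(\gamma))}\geq e^{-\theta-\|\varphi\|}\geq e^{-2\theta}.$$
Fix $A_0\in\cK$, and consider the corrected products $w$ of $\nu$ successive blocks, starting at $A_0$.
By Step~1, the plane obtained after each block lies in $\cK$.
The element $w$ determines the final plane $wA_0$.
So by Step~3, applied from the last block to the first, each $w\in\Gamma$ comes from at most $M^\nu$ sequences of blocks.

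By \eqref{eqn:additive} and $\theta\geq C_1\|\varphi\|$, the number $\varphi(\mu(w))$ exceeds the sum of the $\varphi(\mu(\gamma))$ over all letters $\gamma$ by at most $3\theta k\nu$.
Since there are finitely many blocks, we also have $\|\mu(w)\|\leq T_0\nu$ for some $T_0$ independent of $\nu$.
Summing over all sequences of blocks gives
$$\sum_{\|\mu(w)\|\leq T_0\nu}e^{-\varphi(\mu(w))}\geq\Big(\frac{Z\,Z_X^{2k}\,e^{-3\theta k}}{M}\Big)^{\nu}\geq\Big(\frac{Z\,e^{-7\theta k}}{M}\Big)^{\nu}.$$
By Lemma~\ref{lem:psi}.(2), the left-hand side grows subexponentially in $\nu$.
Therefore $Z\leq Me^{7\theta k}$, and we conclude by \eqref{eqn:theta-k}.
\end{proof}

\section{Existence of a nearly critical alphabet} \label{sec:alphabet}

In this section we prove Theorem~\ref{thm:count}.
The idea is to lower $\rho$ as far as possible, while staying above $\psi$.
If a weight can be subtracted many times, then elements on which it is large contribute little to the sum.
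If it cannot, then there is a nearly critical alphabet on which it is large.

\begin{proof}[Proof of Theorem~\ref{thm:count}]
Fix signs $s_1,\dots,s_n\in\{\pm1\}$, and let
$$\cW:=\{X\in\aaa \,:\, s_i\lambda_i(X)\geq0\text{ for all } i\}.$$
Finitely many such cones cover $\aaa$, so it is enough to bound the part of the sum where $\mu(\gamma)\in\cW$.
Let $\Lambda:=C_0+1$, where $C_0$ is the constant of Proposition~\ref{prop:Kraft}.

\medskip

$\bullet$ \textbf{Step 1: choosing $\varphi$.}
For $t\in[0,\Lambda]^n$, set
$$\varphi_t:=-\sum_{s_i=-1}\lambda_i-\sum_{i=1}^nt_is_i\lambda_i.$$
On $\cW$ we have $\varphi_t=\rho-\sum_it_i|\lambda_i|$.
As $t$ ranges over $[0,1]^n$, the forms $\varphi_t$ are exactly the forms $-\sum_ic_i\lambda_i$ with $c_i\in[0,1]$, and their pointwise maximum is $\rho$.
By Proposition~\ref{prop:growth} and Lemma~\ref{lem:psi}.(3), the compact set
$$\{t\in[0,\Lambda]^n \,:\, \psi\leq\varphi_t\}$$
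is nonempty.
Choose $t$ in it maximizing $\sum_it_i$.
Set $\varphi:=\varphi_t$ and $\cT:=\{i:t_i<\Lambda\}$.
Then
\begin{equation} \label{eqn:slack}
\rho\geq\varphi+\Lambda\sum_{i\notin\cT}|\lambda_i|\quad\text{on }\cW.
\end{equation}
If $\cT=\emptyset$, then $\rho\geq\varphi+\|\cdot\|/C_0$ on $\cW$, since the $\lambda_i$ span $\aaa^*$.
In that case the sum of $e^{-\rho(\mu(\gamma))}$ over all $\gamma$ with $\mu(\gamma)\in\cW$ converges, by Lemma~\ref{lem:psi}.(2), and we are done.
From now on we assume $\cT\neq\emptyset$.

\medskip

$\bullet$ \textbf{Step 2: choosing $X$.}
Let $\eps>0$ be small, and let $0<\eta\leq\eps^{n+1}$ satisfy $\eta\leq\Lambda-t_i$ for all $i\in\cT$.
By maximality of $t$, no convex combination of the forms $\varphi-\eta s_i\lambda_i$, for $i\in\cT$, lies above $\psi$.
By Lemma~\ref{lem:psi}.(3), there exists $Y\in\aaa$ with
$$\psi(Y)>\varphi(Y)-\eta\,m_Y,\qquad\text{where } m_Y:=\min_{i\in\cT}s_i\lambda_i(Y).$$
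Since $\psi\leq\varphi$, we have $m_Y>0$.

One of the $n+1$ intervals $[\eps^{j+1}m_Y,\eps^jm_Y)$, for $0\leq j\leq n$, contains none of the numbers $|\lambda_i(Y)|$.
Write it as $[\eps m',m')$.
Then $\psi(Y)>\varphi(Y)-\eps m'$.
By definition of $\psi$, we can choose $T$ very large and $Y'$ very close to $Y$ so that $X:=TY'$ satisfies the hypotheses of Proposition~\ref{prop:Kraft}, with
$$m:=Tm'/2\qquad\text{and}\qquad\theta:=T\eps m'.$$
We can also arrange that $I^0$ is the set of $i$ with $|\lambda_i(Y)|<\eps m'$, and that $\lambda_i(X)$ has the sign of $\lambda_i(Y)$ for $i\notin I^0$.
Note that $\theta/m=2\eps$.
Note also that each $i\in\cT$ lies in $I^+$ if $s_i=1$, and in $I^-$ if $s_i=-1$.

The forms $\lambda_i$, for $i\in I^0$, do not span $\aaa^*$.
Otherwise we would have $\|Y\|\leq C_0\eps m'\leq C_0\eps\|Y\|$, which is impossible for small $\eps$.
Hence $D^0\leq D_*$.

\medskip

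$\bullet$ \textbf{Step 3: summation.}
Consider $\gamma\in\Gamma$ with $\mu(\gamma)\in\cW$ and $\gamma\cdot B_R\cap B_R\neq\emptyset$.
Let $\tau$ be the integer part of $\sum_{i\notin\cT}|\lambda_i(\mu(\gamma))|$.
For $i\in\cT$, the number $\lambda_i(\mu(\gamma))$ is zero or has the sign $s_i$.
Therefore $\gamma\in\Sigma(R,\tau+1)$.
By \eqref{eqn:slack} and Proposition~\ref{prop:Kraft}, the sum of $e^{-\rho(\mu(\gamma))}$ over all such $\gamma$ is at most
$$\sum_{\tau=0}^{\infty}e^{-\Lambda\tau}\sum_{\gamma\in\Sigma(R,\tau+1)}e^{-\varphi(\mu(\gamma))}\leq C\,R^{D_*+2C_0\eps}\sum_{\tau=0}^{\infty}e^{-\tau}.$$
Since $\eps$ is arbitrarily small and $C_0$ is absolute, the theorem follows.
\end{proof}

\section{Actions of finite covolume} \label{sec:covolume}

\subsection{Proof of Corollary~\ref{cor:volume}} \label{subsec:proof-volume}

By Zariski density, $L$ preserves Haar measure, so $\sum_i\lambda_i=0$.
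Any nonzero $X\in\aaa$ therefore has a positive weight and a negative weight, and $D-D_*\geq2$.

Suppose $\gamma\cdot x=y$ with $x,y\in B_R$.
Then $\gamma\cdot u=y\,\ell(\gamma)(x^{-1}u)$, and so
$$\gamma\cdot B_R\cap B_R\subset y\,\big(\ell(\gamma)(B_{C_0R})\cap B_{C_0R}\big).$$
Since boxes are $K$-invariant, we obtain
$$\vol(\gamma\cdot B_R\cap B_R)\leq C_0\,R^D\,e^{-\rho(\mu(\gamma))}.$$

The action of $\Gamma$ on $U$ is faithful and algebraic, hence free outside a null set.
Let $\cD$ be a measurable fundamental domain, and set $N_R(x):=\#\{\gamma\in\Gamma:\gamma\cdot x\in B_R\}$.
Unfolding and applying Theorem~\ref{thm:count}, we get
$$\int_{\cD}N_R=\vol(B_R),\qquad\int_{\cD}N_R^2=\sum_{\gamma\in\Gamma}\vol(\gamma\cdot B_R\cap B_R)\leq C\,R^{D+D_*+\eps}.$$
By the Cauchy--Schwarz inequality, the subset of $\cD$ where $N_R>0$ has volume at least $c\,R^{2D-(D+D_*+\eps)}$.
This is the volume of the image of $B_R$ in $\Gamma\backslash U$. \qed

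\medskip

The same computation shows that for any volume-preserving action of finite covolume, the sum in Theorem~\ref{thm:count} is at least $cR^D$.

\subsection{Proof of Theorem~\ref{thm:nil}} \label{subsec:proof-nil}

We use the following classical results.

\begin{fact} \label{fact:classical}
\begin{enumerate}[(a)]
\item \emph{(Malcev, see \cite[Ch.\,II]{R})} A discrete subgroup of a unipotent real algebraic group is finitely generated and cocompact in its Zariski closure.
\item \emph{(Auslander, see \cite[Th.\,8.24]{R})} Let $\Gamma$ be a discrete subgroup of a Lie group $G$, and let $Q$ be a closed connected solvable normal subgroup of $G$.
Then the closure of the image of $\Gamma$ in $G/Q$ has solvable identity component.
\item \emph{(see \cite[Lem.\,2.2]{Mi})} A discrete subgroup of an amenable Lie group with finitely many connected components is virtually polycyclic.
\item \emph{(see \cite[Lem.\,4.36]{R})} If $\Gamma$ is a virtually polycyclic real linear group, then the dimension of the unipotent radical of its Zariski closure is at most the Hirsch length of $\Gamma$.
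\end{enumerate}
\end{fact}

We argue by induction on $\dim U$.
If $U$ is trivial, then $\Gamma$ is finite.
Suppose that $U$ is nontrivial.
Passing to a subgroup of finite index, we may assume that $G$ is Zariski-connected.
The kernel of the action of $\Gamma$ is finite, and finite extensions of virtually polycyclic groups are virtually polycyclic.
So we may replace $L$ by the Zariski closure of its image in $\mathrm{Aut}(U)$, and assume that it acts faithfully.
The group $\Gamma$ is discrete in $G$, because it acts properly discontinuously.

We claim that $\Gamma_1:=\Gamma\cap U$ is nontrivial.
Suppose not.
Let $Q$ be the identity component of the solvable radical of $G$, so that $U\subset Q$ and $\ell(Q)$ is central in $L$.
Any $z\in\Gamma\cap Q$ satisfies $[z,\Gamma]\subset\Gamma\cap U=\{1\}$, and is therefore central in $G$.
Write $z=ul$.
Then $l$ acts on $U$ as conjugation by $u^{-1}$.
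This automorphism is both semisimple and unipotent, so $l=1$ by faithfulness, and $z\in\Gamma_1$.
Thus $\Gamma\cap Q=\{1\}$.

By Fact~\ref{fact:classical}.(b), the closure of the image of $\Gamma$ in $G/Q$ has a solvable Lie algebra.
By Zariski density this Lie algebra is an ideal in the semisimple Lie algebra of $G/Q$, so it is zero.
Hence $\Gamma$ embeds discretely in $G/Q$, and a fortiori in $L$.
If $L$ is compact, then $\Gamma$ is finite and has infinite covolume.
If $L$ is noncompact, then we are in the setting~\ref{setting}, and the covolume is infinite by Corollary~\ref{cor:volume}.
This contradiction proves the claim.

Let $U_1$ be the Zariski closure of $\Gamma_1$.
It is a connected normal subgroup of $G$ of positive dimension.
By Fact~\ref{fact:classical}.(a), the group $\Gamma_1$ is polycyclic and cocompact in $U_1$.
The group $\Gamma/\Gamma_1$ is Zariski-dense in $L\ltimes(U/U_1)$.
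Let us check that it satisfies the other hypotheses of the theorem.
\begin{itemize}
\item The preimage in $U$ of a compact subset of $U/U_1$ is contained in $\Gamma_1\cdot B_s$ for some $s$.
So $\Gamma/\Gamma_1$ acts properly discontinuously on $U/U_1$.
\item Since $\Gamma$ normalizes the lattice $\Gamma_1$, it preserves the Haar measure of $U_1$.
So it preserves the Haar measure of $U/U_1$.
\item The fibers of $\Gamma_1\backslash U\to U/U_1$ are compact and all have the same volume.
So $\Gamma/\Gamma_1$ has finite covolume in $U/U_1$.
\end{itemize}
By induction, $\Gamma/\Gamma_1$ is virtually polycyclic and acts cocompactly on $U/U_1$.
Therefore $\Gamma$ is virtually polycyclic and acts cocompactly on $U$. \qed

\medskip

Let us also justify the example in Section~\ref{subsec:counting}.
By irreducibility, the group of translations in $\Gamma$ is either trivial or a lattice in $\RR^n$.
A lattice would have finite index in $\Gamma$, by proper discontinuity, and the linear part would be finite.
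So $\ell|_\Gamma$ is injective.
Its image is discrete by Fact~\ref{fact:classical}.(b) and Zariski density, as above.

\subsection{Proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:manifolds}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write the Zariski closure of $\Gamma$ as $G=L\ltimes U$.
The reductive group $L$ fixes a point $o\in\RR^n$, and $G\cdot o=U\cdot o$.
It is clear that (3) implies (1) and~(2).
We show that each of (1) and (2) implies
\begin{itemize}
\item[$(*)$] the stabilizer of $o$ in $U$ is trivial,
\end{itemize}
and that $(*)$ implies (3).

Obviously (1) implies $(*)$.
Assume (2).
By Fact~\ref{fact:classical}.(c), the group $\Gamma$ is virtually polycyclic.
It acts properly discontinuously on the contractible manifold $U\cdot o$.
So its Hirsch length, which equals its virtual cohomological dimension, is at most $\dim U\cdot o$.
By Fact~\ref{fact:classical}.(d), we get $\dim U\leq\dim U\cdot o$.
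The stabilizer of $o$ in $U$ is thus finite and unipotent, hence trivial.

Now assume $(*)$.
The map $u\mapsto u\cdot o$ is $G$-equivariant, so $\Gamma$ acts properly discontinuously on $U$.
Let $V$ be an $L$-invariant complement to the tangent space of $U\cdot o$ at $o$.
Consider the polynomial map
$$\Theta:U\times V\longrightarrow\RR^n,\qquad\Theta(u,v):=u\cdot(o+v).$$
It is $G$-equivariant, where $G$ acts on $V$ through $\ell$.
Since $U$ preserves volume, the Jacobian of $\Theta$ at $(u,v)$ is a polynomial $J(v)$, and $J(0)\neq0$.

By B\'ezout's theorem, each fiber of $\Theta$ contains a bounded number of points where $J\neq0$.
Moreover, the $\Gamma$-translates of $B_1\times V$ have bounded overlap.
So each $\Gamma$-orbit in $\RR^n$ has a bounded number of preimages in $B_1\times V$ at which $J\neq0$.
The area formula and the finiteness of the covolume give
$$\vol(B_1)\int_V|J(v)|\,\mathrm{d}v<+\infty.$$
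A nonzero polynomial on a vector space of positive dimension is not integrable, so $V=\{0\}$.
Thus $U\cdot o$ is open.
It is also closed, being an orbit of a unipotent group.
Hence $U$ acts simply transitively, and identifies Haar measure with a multiple of Lebesgue measure.
Theorem~\ref{thm:nil} now gives (3).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:manifolds}]
Write $M=\Gamma\backslash\RR^n$, and let $H$ be the Zariski closure of the linear part of $\Gamma$.
If $H$ is reductive, then $U$ consists of translations, and condition~(1) of Theorem~\ref{thm:main} holds.
This is the case whenever the linear part is completely reducible.

Suppose that $H$ is a nonreductive subgroup of $\mathrm{O}(n-1,1)$.
Its unipotent radical fixes a unique isotropic line, which is then $H$-invariant.
So $H\ltimes\RR^n$ is amenable, and condition~(2) holds by Fact~\ref{fact:classical}.(c).

In both cases we conclude by Theorem~\ref{thm:main}.
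\end{proof}

\end{document}
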